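\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\les}{\lambda_{\mathrm{ess}}}
\def\phi{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Entropy, Dirichlet energy and phase transitions]{Entropy, Dirichlet energy and phase transitions for geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

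\begin{abstract}
We consider the geodesic flow of a complete manifold of variable pinched negative curvature whose critical exponent exceeds half the volume growth of the convex hull of the limit set. Neither geometric finiteness nor an entropy gap at infinity is assumed. We show that the entropy an invariant measure must give up in order to distribute its mass in a given way is, up to constants, a Dirichlet energy on the convex core. The gap between the topological entropy and the entropy at infinity is comparable to the bottom of the essential spectrum of the associated Laplacian. The pressure is comparable to the ground state energy of a Schr\"odinger operator, so that phase transitions are governed by Hardy inequalities. When the Bowen--Margulis measure is finite we characterise the observables that diffuse. They include all those which are odd under time reversal.
\end{abstract}

\maketitle

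\section{Introduction}

The subject of this paper is the way in which entropy constrains the position of an invariant measure for the geodesic flow on a non-compact manifold. Following work in homogeneous dynamics \cite{elmv,ekp}, Iommi, Riquelme and Velozo \cite{irv} took up two questions in variable negative curvature. How much entropy can a sequence of measures keep while its mass moves away? When does the pressure have a phase transition? For extended Schottky groups they answered both in terms of the \emph{entropy at infinity}
\[
h_\infty=\sup_{\nu_k\rightharpoonup0}\ \limsup_{k\to\infty}h_{\nu_k},
\]
where the supremum is over sequences of invariant probability measures tending vaguely to zero.

The theory has since been extended to geometrically finite manifolds \cite{rv}, to all manifolds of pinched negative curvature \cite{st,ve,gst}, and to more general flows \cite{ctw}. Its central notion is \emph{strong positive recurrence}, which means that $h_\infty$ is smaller than the topological entropy $\delta$. Two difficulties remain. For a geometrically infinite manifold it is hard to decide whether $h_\infty<\delta$. And if $h_\infty=\delta$, as for every infinite regular cover, the escape of mass inequality places no restriction on where the mass is.

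In constant curvature there is another tool. The total mass $\phi$ of a Patterson--Sullivan density is an eigenfunction of the Laplacian, and it lies at the bottom of the spectrum when $\delta>(n-1)/2$ \cite{su}. This identity is lost in variable curvature. Schapira and Tapie \cite[Section 7.2]{st} nevertheless described $h_\infty$ as a dynamical analogue of the bottom of the essential spectrum. We turn this analogy into a theorem, and show that a single weighted Laplacian answers both questions above up to multiplicative constants.

Throughout, $X$ is an $n$-dimensional Hadamard manifold whose sectional curvature lies in $[-b^2,-1]$ and has bounded derivatives. The group $\Gamma$ of isometries of $X$ is discrete, torsion-free and non-elementary, with critical exponent $\delta$, and $M=X/\Gamma$. We write $\M_g$ for the set of probability measures on $T^1M$ invariant under the geodesic flow $(g_t)$. Let $\cC\subset X$ be the convex hull of the limit set, and $N$ its open $1$-neighbourhood.

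\begin{definition}
The manifold $M$ has \emph{property (H)} if $\omega<2\delta$, where
\[
\omega=\limsup_{r\to\infty}\frac1r\log\sup_{p\in X}\operatorname{vol}\big(N\cap B(p,r)\big).
\]
\end{definition}

This is the counterpart of the condition $\delta>(n-1)/2$. It holds whenever $\delta>(n-1)b/2$, for all geometrically finite hyperbolic manifolds, and for all non-elementary regular covers of convex cocompact manifolds. It does not hold for every manifold, and it cannot simply be dropped (Example \ref{ex:H}).

Fix any Patterson--Sullivan density $(\mu_x)_{x\in X}$ of dimension $\delta$, and let $\phi(x)=\mu_x(\partial X)$. For functions on $N/\Gamma$ put
\[
\|u\|^2=\int_{N/\Gamma}u^2\phi^2\,dx,\qquad \E(u)=\int_{N/\Gamma}|\nabla u|^2\phi^2\,dx,
\]
and let $H^1$ be the space where both are finite. A measure $\nu\in\M_g$ lifts to a measure $\widehat\nu\otimes dt$ on $T^1X$, where $\widehat\nu$ lives on pairs of distinct points of $\partial X$. With $d_x$ the visual metric, we define the \emph{profile} of $\nu$ and its normalised square root by
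\[
\rho_\nu(x)=\int d_x(\eta,\xi)^{2\delta}\,d\widehat\nu(\eta,\xi),\qquad u_\nu=\sqrt{\rho_\nu}/\phi .
\]
Up to a bounded factor, $\rho_\nu$ is the projection of $\nu$ to $M$ smoothed by the kernel $e^{-2\delta d}$, and $\|u_\nu\|\asymp1$. If $\nu$ is the measure of maximal entropy, then $u_\nu$ is constant. Our first result is the following.

\begin{theorem}\label{thm:A}
Suppose that $M$ has property (H). There is $C\ge1$ such that:
\begin{enumerate}
\item Every $\nu\in\M_g$ satisfies $\E(u_\nu)\le C(\delta-h_\nu)$.
\item If $u\in H^1$, $\|u\|=1$ and $\kappa>\E(u)$, then some $\nu\in\M_g$ satisfies
\[
\delta-h_\nu+\int_{N/\Gamma}(u^2-Cu_\nu^2)_+\,\phi^2dx\le C\kappa .
\]
\end{enumerate}
\end{theorem}

Thus the entropy defect of a deterministic flow behaves like the Donsker--Varadhan functional \cite{dv} of a reversible diffusion. For countable Markov shifts, R\"uhr and Sarig \cite{rs} bound the distance to the measure of maximal entropy by the square root of the entropy defect, and show that strong positive recurrence is necessary for this. Part (1) is a local statement of the same kind which needs no recurrence assumption, nor even the existence of a measure of maximal entropy.

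Let $\les$ be the infimum of $\liminf\E(u_k)$ over sequences with $\|u_k\|=1$ that tend to zero in $L^2$ on bounded sets. This is the bottom of the essential spectrum of $-\phi^{-2}\operatorname{div}(\phi^2\nabla)$ on $N/\Gamma$, with Neumann conditions.

\begin{theorem}\label{thm:B}
If $M$ has property (H) and is not convex cocompact, then
\[
C^{-1}\les\le\delta-h_\infty\le C\les .
\]
In particular, $M$ is strongly positively recurrent if and only if $\les>0$.
\end{theorem}

We turn to the pressure $P(F)=\sup_{\nu\in\M_g}(h_\nu+\int F\,d\nu)$. For a bounded measurable $V\ge0$ on $N/\Gamma$, define a Lipschitz potential and a ground state energy by
\[
F_V(p)=\int_Ne^{-2\delta d(p,x)}V(x)\,dx,\qquad
\mathbf e(V)=\sup_{\|u\|=1}\Big(\int_{N/\Gamma}Vu^2\phi^2dx-\E(u)\Big).
\]
We regard $F_V$ as a function of the base point on $T^1M$. If $V$ varies slowly, for instance if $V=(1+d(o,\cdot))^{-q}$, then $F_V\asymp V$ on $N$.

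\begin{theorem}\label{thm:C}
Suppose that $M$ has property (H). For all measurable $V\colon N/\Gamma\to[0,1]$,
\[
\mathbf e(V/C)\le P(F_V)-\delta\le\mathbf e(CV).
\]
In particular, $P(tF_V)=\delta$ for some $t>0$ if and only if the Hardy inequality $\int Vu^2\phi^2dx\le C_V\,\E(u)$ holds on $H^1$ for some constant $C_V$.
\end{theorem}

Suppose that $h_\infty=\delta$ and that $V\ne0$ vanishes at infinity. Then $P(tF_V)$ equals $\delta$ up to some $t'\ge0$ and is larger afterwards, which is the kind of phase transition found in \cite{irv}. Theorem \ref{thm:C} decides whether $t'>0$, and gives the order of the transition when $t'=0$ (Example \ref{ex:pt}). In these three theorems $C$ depends only on $n$, $b$, $\delta$ and the growth bound in (H).

Our last result concerns fluctuations. The central limit theorem is classical for compact manifolds \cite{ra}. For geometrically finite hyperbolic manifolds with $\delta>(n-1)/2$ it was proved by means of a diffusion in \cite{efl}. Write $S_Tf=\int_0^Tf\circ g_t\,dt$, and let $\check u$ be the local average of $u$ defined in subsection \ref{ss:avg}. H\"older functions are understood to be bounded and uniformly H\"older.

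\begin{theorem}\label{thm:D}
Suppose that $M$ has property (H) and that its Bowen--Margulis measure $m$ is finite, of mass one. For a H\"older function $f$ on $T^1M$ the following are equivalent:
\begin{enumerate}
\item $\int(S_Tf)^2dm=O(T)$;
\item $(\int f\check u\,dm)^2\le C_f\,\E(u)$ for some $C_f$ and all $u\in H^1$.
\end{enumerate}
When they hold, $T^{-1/2}S_Tf$ converges in law to a centred Gaussian. Its variance is positive unless $f$ has zero integral on every closed orbit. If $f(-v)=-f(v)$, then (1) and (2) always hold, and $(T^{-1/2}S_{tT}f)_{t\ge0}$ converges in law to a multiple of Brownian motion.
\end{theorem}

So the winding of a bounded H\"older $1$-form is diffusive however heavy the tails of the excursions to infinity are. Example \ref{ex:crit} is a manifold to which this applies and for which $h_\infty=\delta$.

The proofs use no coding. Everything rests on Proposition \ref{prop:corr}, which computes correlations up to a bounded error, uniformly over \emph{all} pairs of conformal densities, doubling or not. This uniformity lets us integrate an $L^2$ estimate along a segment of densities and obtain an entropy estimate, a device known in information theory \cite{crs}. Several other ideas are adapted from elsewhere. Molecules come from harmonic analysis \cite{cw}. Our splitting into forward and backward parts imitates that of Lyons and Zheng \cite{lz}, and condition (2) of Theorem \ref{thm:D} is that of Kipnis and Varadhan \cite{kv}. Lemma \ref{lem:schur} is in the spirit of \cite{fnv}.

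\section{Preliminaries on negative curvature and conformal densities}

We write $A\lesssim B$ or $A=O(B)$ when the implied constant depends only on $n,b,\delta$, the growth bound in (H), and parameters fixed in the context ($R$, $r$, $\alpha$). Functions on a quotient are identified with their lifts. When integrating a $\Gamma$-invariant function of several variables, we may choose which variable is taken modulo $\Gamma$, and we do so without comment.

\subsection{Geometry}
Let $(p|q)_x$ be the Gromov product of $p,q\in X\cup\partial X$, and let $B_\xi(x,y)=\lim_{z\to\xi}(d(x,z)-d(y,z))$. Then
\begin{gather}
e^{-(p|q)_x}\le e^{-(p|z)_x}+e^{-(z|q)_x},\label{eq:tri}\\
B_\xi(x,y)=d(x,y)-2(x|\xi)_y=2(y|\xi)_x-d(x,y),\label{eq:bus}
\end{gather}
where \eqref{eq:tri} is the strong hyperbolicity of CAT$(-1)$ spaces \cite{bo,ns}. The visual metric is $d_x(\eta,\xi)=e^{-(\eta|\xi)_x}$. The unit vector $v_{x,\xi}$ at $x$ pointing to $\xi$ is a $2$-Lipschitz function of $\xi$ for $d_x$. Put
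\[
K(x,y)=e^{-\delta d(x,y)},\qquad \chi_x(\eta,\xi)=d_x(\eta,\xi)^{2\delta},
\]
so that $\chi_y=e^{\delta B_\eta(x,y)+\delta B_\xi(x,y)}\chi_x$.

For $v\in T^1X$ with base point $\pi v$ and endpoints $v^\pm$, set $\iota v=-v$, $\chi_x(v)=\chi_x(v^-,v^+)$ and
\[
s_x(v)=(v^-|v^+)_x,\qquad t_x(v)=\tfrac12\big(B_{v^+}(\pi v,x)-B_{v^-}(\pi v,x)\big).
\]
Up to $O(1)$, the geodesic of $v$ is closest to $x$ at time $t_x(v)$, at distance $s_x(v)$. We have $t_x\circ g_t=t_x-t$, $t_x\circ\iota=-t_x$ and
\begin{equation}\label{eq:st}
d(x,\pi v)=s_x(v)+|t_x(v)|+O(1).
\end{equation}

The set $N$ is convex, and $\operatorname{vol}(N\cap B(x,1))\asymp1$ for $x\in N$. From now on we assume (H), and fix $\varepsilon>0$ with $\omega+4\varepsilon<2\delta$. Uniformly in $p$ and $v$,
\begin{equation}\label{eq:vol}
\int_NK(p,x)^2e^{3\varepsilon d(p,x)}dx\lesssim1,\qquad
\int_{N\cap\{|t_x(v)|\le R\}}\chi_x(v)e^{3\varepsilon s_x(v)}dx\lesssim1 .
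\end{equation}

\subsection{Conformal densities}
By a \emph{conformal density} we mean a family $(\mu_x)$ of non-zero finite measures on $\partial X$ with $d\mu_y(\xi)=e^{\delta B_\xi(x,y)}d\mu_x(\xi)$. No invariance is required. Let $\phi$ be its mass, and let $\cO_x(y,r)$ be the set of $\xi$ such that $[x,\xi)$ meets $B(y,r)$. Then
\begin{equation}\label{eq:shadow}
\begin{gathered}
K(x,y)\phi(y)\le\phi(x),\qquad \mu_x(\cO_x(y,r))\lesssim K(x,y)\phi(y),\\
\int_X\mu_x(\cO_x(y,r))e^{-\varepsilon d(x,y)}dy\lesssim\phi(x).
\end{gathered}
\end{equation}
The first two follow from \eqref{eq:bus} and the last from Fubini's theorem. Two densities $\mu^\pm$ define the measure $\widehat m=\chi_x^{-1}\mu^-_x\otimes\mu_x^+$ on pairs of distinct points, which does not depend on $x$, and the flow-invariant measure $\widetilde m=\widehat m\otimes dt$ on $T^1X$.

Unless stated otherwise, $\mu^\pm=\mu$ is our Patterson--Sullivan density, which is $\Gamma$-equivariant and supported on the limit set. Then $\widetilde m$ descends to the $\iota$-invariant Bowen--Margulis measure $m$. Its support $\Omega$ lies over $\cC/\Gamma$ and carries every $\nu\in\M_g$. By \eqref{eq:shadow}, a ray ending at an atom of $\mu$ eventually leaves every compact subset of $M$. If $m$ is finite, then it is ergodic and $\mu$ has no atoms \cite{ro}.

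Fix a smooth even function $\tau\colon\R\to[0,1]$ of integral one which is positive exactly on $(-1,1)$. For a function $V$ on $N$ put
\[
e_x=\chi_x\,\tau(t_x),\qquad V^\flat=\int_NV(x)e_x\,dx .
\]
By \eqref{eq:st}, for $\Gamma$-invariant $V\ge0$ and $\nu\in\M_g$,
\begin{equation}\label{eq:prof}
\int V^\flat d\nu=\int_{N/\Gamma}V\rho_\nu\,dx\asymp\int F_V\,d\nu .
\end{equation}
Since $1^\flat\asymp1$ on $\Omega$, we get $\|u_\nu\|\asymp1$. In the same way $\|1\|<\infty$ if and only if $m$ is finite.

\subsection{Pressure and escape of mass}
We use the following two results.

\begin{theorem}[\cite{op}, {\cite[Theorem 1.1]{pps}}]\label{thm:vp}
If $W$ is bounded and uniformly continuous on $T^1M$, then $P(W)$ is the critical exponent of $s\mapsto\sum_{\gamma\in\Gamma}\exp\int_o^{\gamma o}(W-s)$. In particular $P(0)=\delta$.
\end{theorem}

The references treat H\"older potentials. Both sides are $1$-Lipschitz for the uniform norm, so the general case follows by approximation.

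\begin{theorem}[{\cite[Theorem 1.3]{gst}}, \cite{ve}]\label{thm:esc}
If $\nu_k\in\M_g$ converges vaguely to a measure of mass $c$, then $\limsup h_{\nu_k}\le c\delta+(1-c)h_\infty$.
\end{theorem}

\subsection{Local averages}\label{ss:avg}
Choose a smooth $\zeta\ge0$ on $[0,\infty)$ which equals $1$ near $0$ and vanishes beyond $1/4$. Put
\[
\theta_x(p)=\frac{\zeta(d(x,p))}{\int_X\zeta(d(y,p))dy},\qquad \check u(p)=\int_N\theta_x(p)u(x)\,dx .
\]
For $u\in H^1$ let $\varpi(x)^2=\int_{N\cap B(x,3)}|u(y)-u(x)|^2dy$. Then
\begin{equation}\label{eq:poinc}
\|\varpi\|^2\lesssim\E(u).
\end{equation}
Indeed, $|u(y)-u(x)|^2\le9\int_0^1|\nabla u|^2(c_{xy}(s))ds$, where $c_{xy}\subset N$ is the geodesic from $x$ to $y$. The map $y\mapsto c_{xy}(s)$ has Jacobian bounded below for $s\ge1/2$, the same holds with $x$ and $y$ exchanged for $s\le1/2$, and $\log\phi$ is Lipschitz.

If $d(p,\cC)<3/4$ then $\int_N\theta_x(p)dx=1$. Hence, for such $p$ and $x\in N\cap B(p,2)$,
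\begin{equation}\label{eq:check}
|\check u(p)-u(x)|+|\nabla\check u(p)|+|\nabla^2\check u(p)|\lesssim\varpi(x).
\end{equation}
We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ the inner product and norm of $L^2(m)$.

\begin{lemma}\label{lem:hardy}
If $u\in H^1$ has bounded support and $\|s\|<\infty$, then
\[
\Big|\langle s^\flat,\check u\rangle-\int_{N/\Gamma}su\,\phi^2dx\Big|\lesssim\|s\|\,\E(u)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $v$ with endpoints $\eta,\xi$ let $U_x(\eta,\xi)=\int\tau(t-t_x(v))\check u(\pi g_tv)dt$, and set $U_x(\xi,\xi)=0$. Then $\langle s^\flat,\check u\rangle=\int_{N/\Gamma}s(x)\iint U_x\,d\mu_xd\mu_x\,dx$. It is enough to prove that
\begin{equation}\label{eq:hardy}
\int_{N/\Gamma}\iint|U_x-u(x)|^2d\mu_xd\mu_x\,dx\lesssim\E(u).
\end{equation}
Let $x'$ be the point of $\cC$ nearest to $x$. If $\eta\ne\xi$ are limit points, $U_x(\eta,\xi)$ is an average of values $\check u(p)$ at points $p\in\cC$ within $O(1)$ of the centre of the triangle $x,\eta,\xi$. If $\eta=\xi$ is an atom, then $U_x(\xi,\xi)=\check u(p)$ for $p$ far along $[x',\xi)$. In both cases $[x',p]\subset\cC$ stays within $O(1)$ of both $[x,\eta)$ and $[x,\xi)$. Integrate \eqref{eq:check} along this segment and apply Cauchy--Schwarz. For some $r=O(1)$ we obtain
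\[
|U_x(\eta,\xi)-u(x)|^2\lesssim\varpi(x)^2+\int_{\{y\in N:\ \eta,\xi\in\cO_x(y,r)\}}\varpi(y)^2e^{\varepsilon d(x,y)}dy .
\]
Since $\mu_x(\cO_x(y,r))^2\lesssim K(x,y)^2\phi(y)^2$, the bounds \eqref{eq:vol} and \eqref{eq:poinc} give \eqref{eq:hardy}.
\end{proof}

\section{Correlations and exponential moments}

\subsection{Molecules}
Fix $R\ge1$ and $\alpha\in(0,1]$.

\begin{definition}
A \emph{molecule} of size $a$ at $x\in N$ is a Borel function $\psi_x$ on $T^1X$ such that
\[
|\psi_x|\le a\,\chi_x\mathbf 1_{\{|t_x|\le R\}},\qquad\int_\R\psi_x(g_tv)\,dt=\chi_x(v)A_x(v^-,v^+),
\]
where the \emph{symbol} $A_x$ is a function on $\partial X\times\partial X$ with $\alpha$-H\"older norm at most $a$ for $d_x$. A \emph{field} is a measurable equivariant family $(\psi_x)_{x\in N}$ of molecules, with an invariant size function $a(x)$. The letter $\psi$ also denotes the sum $\int_N\psi_x\,dx$.
\end{definition}

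If $\beta$ is H\"older on $\partial X$, then $\beta(v^+)e_x(v)$ is a molecule with symbol $\beta(\xi)$. An $\alpha$-H\"older function supported over $B(x,R)$ is a molecule whose size is at most a constant times its H\"older norm. This is because two geodesics passing near $x$ which share one endpoint, and whose other endpoints are at $d_x$-distance $\epsilon$, are $O(\epsilon)$-close near $x$.

In the next proposition the acting group $G$ is either $\Gamma$ or the trivial group. The densities $\mu^\pm$ are arbitrary $G$-equivariant conformal densities, with masses $\phi^\pm$. Inner products refer to the quotient of $\widetilde m$ by $G$, and $\|a\|^2=\int_{N/G}a^2\phi^-\phi^+dx$. Put
\[
a^\sharp=\int_{N\cap\{|t_x|\le R\}}a(x)\chi_xe^{\varepsilon s_x}dx .
\]
By \eqref{eq:vol} and Cauchy--Schwarz, $(a^\sharp)^2\lesssim\int_{N\cap\{|t_x|\le R\}}a^2\chi_x\,dx$. Therefore
\begin{equation}\label{eq:sharp}
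\|\psi\|_2\le\|a^\sharp\|_2\lesssim\|a\| .
\end{equation}
Let $G_\lambda f=\int_0^\infty e^{-\lambda t}f\circ g_t\,dt$, and let $\xi_{xy}$ be the endpoint of the ray from $x$ through $y$.

\begin{proposition}\label{prop:corr}
Let $\psi,\psi'$ be fields with symbols $A,A'$ and square integrable sizes $a,a'$. For $0<\lambda\le1$, the number $\langle\psi,G_\lambda\psi'\rangle$ differs by $O(\|a\|\,\|a'\|)$ from
\[
\int_{N/G}\int_Ne^{-(\delta+\lambda)d(x,y)}\Big(\int A_x(\eta,\xi_{xy})\,d\mu_x^-(\eta)\Big)\Big(\int A'_y(\xi_{yx},\xi)\,d\mu^+_y(\xi)\Big)dy\,dx .
\]
The implied constant is independent of $\lambda$ and of $\mu^\pm$.
\end{proposition}

\begin{proof}
We have $\langle\psi,G_\lambda\psi'\rangle=\int_{N/G}\int_N\int J\,d\widehat m\,dy\,dx$, where for $v$ with endpoints $\eta,\xi$
\[
J=\int_0^\infty e^{-\lambda t}\int_\R\psi_x(g_sv)\psi'_y(g_{s+t}v)\,ds\,dt .
\]
Fix $x,y$ and let $d=d(x,y)$. We compare $J\,d\widehat m$ with
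\begin{equation}\label{eq:main}
e^{-\lambda d}K(x,y)A_x(\eta,\xi_{xy})A'_y(\xi_{yx},\xi)\,d\mu_x^-(\eta)\,d\mu_y^+(\xi).
\end{equation}
Put $i=(\eta|y)_x$, $j=(\xi|x)_y$ and $\ell=d-i-j$. By \eqref{eq:bus}, $\ell=t_y(v)-t_x(v)$. Hence only times with $|t-\ell|\le2R$ contribute to $J$. Let $L=2R+1$.

Suppose first that $\ell\ge L$. Since $(y|\xi)_x=i+\ell$ and $(x|\eta)_y=j+\ell$, inequality \eqref{eq:tri} gives
\[
s_x=i+O(e^{-\ell}),\quad s_y=j+O(e^{-\ell}),\quad d_x(\xi,\xi_{xy})+d_y(\eta,\xi_{yx})\lesssim e^{-\ell}.
\]
In particular
\[
\chi_x\chi_y\,d\widehat m=e^{-2\delta s_y}e^{-\delta(d-2j)}d\mu_x^-d\mu_y^+=(1+O(e^{-\ell}))K(x,y)\,d\mu^-_xd\mu^+_y .
\]
The restriction $t>0$ in $J$ is vacuous, and $|e^{-\lambda t}-e^{-\lambda d}|\lesssim\lambda(1+i+j)e^{-\lambda\ell}$ for the relevant $t$. It follows that $J\,d\widehat m$ and \eqref{eq:main} differ by at most a constant times
\begin{equation}\label{eq:err}
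a(x)a'(y)\,w(\ell)\,e^{\varepsilon(s_x+s_y)}\chi_x\chi_y\,d\widehat m,\qquad w(t)=e^{-\alpha|t|}+\lambda e^{-\lambda|t|}.
\end{equation}
On $\{\ell<L\}$, the measure $J\,d\widehat m$ is itself bounded by a multiple of \eqref{eq:err}, because $J=0$ for $\ell<-2R$. The total integral of \eqref{eq:err} is
\[
\lesssim\int_\R w(t)\langle a^\sharp,a'^\sharp\circ g_t\rangle\,dt\lesssim\|a\|\,\|a'\| .
\]

It remains to bound \eqref{eq:main} on $\{\ell<L\}$, a set which includes the diagonal $\eta=\xi$. There the point of $[x,y]$ at distance $i$ from $x$ is within $O(1)$ of both $[x,\eta)$ and $[y,\xi)$. So for some $r=O(1)$,
\[
K(x,y)\,\mu^-_x\!\otimes\mu^+_y\{\ell<L\}\lesssim\int_NK(x,z)\mu^-_x(\cO_x(z,r))\,K(y,z)\mu_y^+(\cO_y(z,r))\,dz .
\]
The remaining error is thus $\lesssim\int_{N/G}(T^-a)(T^+a')\,dz$, where
\[
T^\pm a(z)=\int_NK(x,z)\mu_x^\pm(\cO_x(z,r))a(x)\,dx .
\]
By Cauchy--Schwarz, \eqref{eq:vol} and the first two bounds in \eqref{eq:shadow},
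\begin{align*}
(T^-a(z))^2\frac{\phi^+(z)}{\phi^-(z)}
&\lesssim\frac{\phi^+(z)}{\phi^-(z)}\int_N\mu_x^-(\cO_x(z,r))^2e^{-\varepsilon d(x,z)}a(x)^2dx\\
&\lesssim\int_N\mu_x^-(\cO_x(z,r))e^{-\varepsilon d(x,z)}\phi^+(x)a(x)^2dx .
\end{align*}
By the last bound in \eqref{eq:shadow}, the integral of this over $z\in N/G$ is $\lesssim\|a\|^2$. The symmetric estimate for $T^+$ and Cauchy--Schwarz complete the proof.
\end{proof}

\subsection{Centred fields}
We return to $G=\Gamma$ and $\mu^\pm=\mu$. Call a field
\begin{itemize}
\item \emph{centred} if $\iint A_x\,d\mu_xd\mu_x=0$ for all $x$;
\item \emph{forward} if $\int A_x(\eta,\xi)\,d\mu_x(\xi)=0$ for all $x,\eta$;
\item \emph{backward} if $\int A_x(\eta,\xi)\,d\mu_x(\eta)=0$ for all $x,\xi$.
\end{itemize}
Composition with $\iota$ exchanges forward and backward fields. A field of $\iota$-odd molecules has antisymmetric symbols, so it is centred. Every centred field splits as
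\begin{equation}\label{eq:split}
\psi=\psi^++\psi^-,\qquad\psi_x^+(v)=\frac{e_x(v)}{\phi(x)}\int A_x(\eta,v^+)\,d\mu_x(\eta),
\end{equation}
with $\psi^+$ forward and $\psi^-$ backward, both of size at most $2a$.

Let $\cD$ be the generator of the flow, which is skew-adjoint on $L^2(m)$. Since $f=(\lambda-\cD)G_\lambda f$, the quadratic form
\[
[f]_\lambda^2:=\langle f,G_\lambda f\rangle=\lambda\|G_\lambda f\|_2^2
\]
is non-negative. Hence
\begin{equation}\label{eq:cs}
|\langle f,G_\lambda f'\rangle+\langle f',G_\lambda f\rangle|\le2[f]_\lambda[f']_\lambda .
\end{equation}

\begin{proposition}\label{prop:sector}
Let $0<\lambda\le1$ and $u\in H^1$. Let $\psi$ be a centred field and $S$ any field, with square integrable sizes $a$ and $s$. Then $[\psi]_\lambda\lesssim\|a\|$, and
\begin{align}
|\langle\psi,G_\lambda S\rangle|&\lesssim([S]_\lambda+\|s\|)\,\|a\|,\label{eq:sector}\\
|\langle S,\check u\rangle|&\lesssim([S]_\lambda+\|s\|)\,(\E(u)+\lambda\|u\|^2)^{1/2}.\label{eq:dual}
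\end{align}
\end{proposition}

\begin{proof}
The main term in Proposition \ref{prop:corr} vanishes if the first field is backward or the second is forward. So $[\psi^\pm]_\lambda\lesssim\|a\|$, and both $\langle\psi^-,G_\lambda S\rangle$ and $\langle S,G_\lambda\psi^+\rangle$ are $O(\|a\|\,\|s\|)$. Together with \eqref{eq:cs}, this proves the first two claims.

For the third, write
\[
\langle S,\check u\rangle=\lambda\langle G_\lambda S,\check u\rangle+\langle G_\lambda S,\cD\check u\rangle .
\]
The first term is at most $\lambda^{1/2}[S]_\lambda\|\check u\|_2\lesssim\lambda^{1/2}[S]_\lambda\|u\|$, by \eqref{eq:sharp}. On $\Omega$, the function $\cD\check u$ is the sum of the molecules $\theta_x\cD\check u$ with $d(x,\cC)\le1/4$. These are $\iota$-odd, and of size $\lesssim\varpi(x)$ by \eqref{eq:check}. Now apply \eqref{eq:sector} and \eqref{eq:poinc}.
\end{proof}

\subsection{Exponential moments}

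\begin{proposition}\label{prop:exp}
There is $C_0$ such that, for every forward field $\psi$ of size $a\le1$, and all $o\in N$, $r\ge1$ and $T\ge0$,
\[
\int_{T^1B(o,r)}\exp\big(S_T(\psi-C_0(a^2)^\flat)\big)\,d\widetilde m\lesssim_r\phi(o)^2 .
\]
\end{proposition}

\begin{proof}
Fix $\eta\in\partial X$. Write $\chi_x=\chi_x(\eta,\cdot)$, $\beta_x=A_x(\eta,\cdot)$ and $k(x)=e^{\delta B_\eta(o,x)}$. For a conformal density $\mu'$, let $\mu'^\eta=\chi_o^{-1}\mu'_o$ on $\partial X\setminus\{\eta\}$. On that set $\chi_x\mu'^\eta=k(x)\mu'_x$. Put
\[
E=\{x\in N:\ d(o,x)\le T,\ (x|\eta)_o\le r+1\},\qquad Z=\{\xi:\ (\xi|\eta)_o\le r+2\}.
\]
By \eqref{eq:tri} and \eqref{eq:bus}, for $x\in E$,
\begin{equation}\label{eq:cone}
k(x)\lesssim K(o,x),\qquad\text{and}\qquad\chi_x\lesssim K(o,x)^2\chi_o\ \text{ outside }Z .
\end{equation}
Points where $a(x)=0$ are omitted from the integrals below.

\emph{Step 1: an $L^2$ inequality.} Let $\mu'$ be any conformal density, with mass $\phi'$. Let $\beta'_x$ have H\"older norm at most $2a(x)$ and $\mu'_x$-integral zero. Apply Proposition \ref{prop:corr} with the trivial group, with $\mu_x^-$ the point mass of weight $k(x)$ at $\eta$, and with $\mu^+=\mu'$. For both fields take $\mathbf 1_E(x)p(x)\beta'_x(v^+)e_x$, where $p$ is any function with $pa$ bounded. The main term vanishes, and letting $\lambda\to0$ gives
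\[
\int\Big(\int_Ep(x)\chi_x\beta'_x\,dx\Big)^2d\mu'^\eta\lesssim\int_Ep^2a^2k\phi'\,dx .
\]
By duality, every bounded Borel function $q$ with $q(\eta)=0$ satisfies
\begin{equation}\label{eq:LP}
\int_E\frac{k}{a^2\phi'}\Big(\int\beta'_xq\,d\mu'_x\Big)^2dx\le C_1\int q^2d\mu'^\eta .
\end{equation}
The constant $C_1$ is independent of $\mu'$ and $E$.

\emph{Step 2: an entropy inequality.} Let $\Phi>0$ be Borel, with $\log\Phi$ bounded and $\Phi(\eta)=1$. Let $h(x)$ and $c(x)$ be the integrals of $\Phi$ and $\beta_x\Phi$ against $\mu_x/\phi(x)$. For $s\in[0,1]$ put $\Phi_s=1+s(\Phi-1)$ and $h_s=1+s(h-1)$. We use \eqref{eq:LP} with
\[
\mu'=\Phi_s\mu,\qquad\beta'_x=\beta_x-sc/h_s,\qquad q=(\Phi-1)/\Phi_s .
\]
Then $\phi'=\phi h_s$ and $\int\beta'_xq\,d\mu'_x=\phi c/h_s$, so
\[
\int_E\frac{k\phi c^2}{a^2h_s^3}\,dx\le C_1\int\frac{(\Phi-1)^2}{\Phi_s}\,d\mu^\eta .
\]
Multiply by $1-s$ and integrate over $[0,1]$. Since $\int_0^1(1-s)h_s^{-3}ds=1/(2h)$, we find
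\begin{equation}\label{eq:ELP}
\int_E\frac{k\phi c^2}{a^2h}\,dx\le2C_1\int(\Phi\log\Phi-\Phi+1)\,d\mu^\eta .
\end{equation}

\emph{Step 3: exponentiation.} Take $C_0=C_1/2$ and $\Phi=e^\Sigma$, where
\[
\Sigma=\int_E\chi_x(\beta_x-C_0a(x)^2)\,dx .
\]
As $E$ is bounded, $\Sigma/\chi_o$ is bounded. So $\Sigma$ is bounded and $\mu^\eta$-integrable. A possible atom at $\eta$ has $\mu_x\{\eta\}\le k(x)\phi(o)$, and $\int_Ek^2dx\lesssim1$ by \eqref{eq:cone}. Therefore
\[
\int\Phi\Sigma\,d\mu^\eta=\int_Ek\phi\,(c-C_0a^2h)\,dx+O(\phi(o)).
\]
Since $c-C_0a^2h\le c^2/(4C_0a^2h)$, inequality \eqref{eq:ELP} yields $\int(\Phi-1)d\mu^\eta\lesssim\phi(o)$. Outside $Z$ we have $1-\Phi\le|\Sigma|\lesssim\chi_o$, by \eqref{eq:cone} and \eqref{eq:vol}. Also $\mu^\eta(Z)\lesssim\phi(o)$. Hence
\begin{equation}\label{eq:Z}
\int_Ze^\Sigma\,d\mu^\eta\lesssim\phi(o).
\end{equation}

\emph{Step 4: back to the flow.} Let $v\in T^1B(o,r)$ with $v^-=\eta$. Then $(\eta|v^+)_o\le r$, so $v^+\in Z$. Moreover
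\[
t_x(v)=(x|v^+)_o-(x|\eta)_o+O(1),\qquad d(o,x)=s_x(v)+|t_x(v)|+O(1).
\]
By \eqref{eq:tri}, the condition $(x|\eta)_o\le r+1$ holds when $t_x(v)$ is large and positive, and it fails when $t_x(v)$ is large and negative. So a point $x$ contributes equally to $\Sigma(v^+)$ and to $S_T(\psi-C_0(a^2)^\flat)(v)$ unless $|t_x|\le O(1)$ or $|T-t_x|\le s_x+O(1)$. Each contribution is $O(\chi_x)$. By \eqref{eq:vol}, applied on unit intervals of values of $t_x$, the integral of $\chi_x$ over these exceptional points is $O(1)$. The two quantities therefore differ by $O(1)$. Since $d\widetilde m=d\mu_o(\eta)\,d\mu^\eta(\xi)\,dt$, the result follows from \eqref{eq:Z}.
\end{proof}

\section{Entropy and distribution of mass}

\begin{lemma}\label{lem:ent}
Let $\psi$ be a forward field of size $a\le1$ whose sum is uniformly continuous. Then every $\nu\in\M_g$ satisfies
\[
\int\psi\,d\nu\le\delta-h_\nu+C_0\int_{N/\Gamma}a^2\rho_\nu\,dx .
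\]
\end{lemma}

The continuity assumption holds if $\psi_x=\beta_x(v^+)e_x$ with uniformly H\"older $\beta_x$. Indeed, the molecules with $d(x,\pi v)\le r$ are equicontinuous at $v$, uniformly in $v$, and the others contribute $O(e^{-\varepsilon r})$ by \eqref{eq:vol}.

\begin{proof}
The function $W=\psi-C_0(a^2)^\flat$ is bounded and uniformly continuous. Fix $o\in N$ and a large $r$. For $\gamma\in\Gamma$ with $T\le d(o,\gamma o)<T+1$, consider
\[
U_\gamma=\{v\in T^1B(o,r):\ g_Tv\in T^1B(\gamma o,r)\}.
\]
By Sullivan's shadow lemma (see \cite{ro}), $\widetilde m(U_\gamma)\ge ce^{-\delta T}$ with $c>0$ independent of $\gamma$. These sets have bounded overlap. On $U_\gamma$ we have $S_TW=\int_o^{\gamma o}W+o(T)$ uniformly. Proposition \ref{prop:exp} shows that the sum of $\exp\int_o^{\gamma o}W$ over these $\gamma$ is at most $e^{\delta T+o(T)}$. By Theorem \ref{thm:vp}, $P(W)\le\delta$. In view of \eqref{eq:prof}, this is the claim.
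\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (1)]
Let $\mathbf b_x(\xi)=\delta v_{x,\xi}-\nabla\log\phi(x)$. This function of $\xi$ is bounded and Lipschitz for $d_x$, and its $\mu_x$-integral is zero. We have
\begin{equation}\label{eq:grad}
\phi^2\,\nabla_x(\chi_x/\phi^2)=\chi_x\,(\mathbf b_x(\eta)+\mathbf b_x(\xi)).
\end{equation}
So the vector field $Y=\nabla\log u_\nu^2$ is bounded by $4\delta$ and satisfies
\[
\rho_\nu Y=\int\chi_x\,(\mathbf b_x(\eta)+\mathbf b_x(\xi))\,d\widehat\nu .
\]
For small $c>0$, the molecules $\psi_x=c\,(Y(x)\cdot\mathbf b_x(v^+))\,e_x$ form a forward field of size $a\lesssim c|Y|$, with $a\le1$. Apply Lemma \ref{lem:ent} to $\nu$ and to $\iota_*\nu$, which have the same entropy and the same profile. Adding the two inequalities gives
\[
c\int_{N/\Gamma}|Y|^2\rho_\nu\,dx\le2(\delta-h_\nu)+O(c^2)\int_{N/\Gamma}|Y|^2\rho_\nu\,dx .
\]
The integral is finite and equals $4\E(u_\nu)$. It remains to fix $c$ small enough.
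\end{proof}

Part (2) will be deduced from Theorem \ref{thm:C}. We first note that odd observables satisfy an effective bound with no recurrence assumption.

\begin{corollary}
If $f$ is $\alpha$-H\"older with norm at most $1$ and $f\circ\iota=-f$, then $(\int f\,d\nu)^2\lesssim\delta-h_\nu$ for all $\nu\in\M_g$.
\end{corollary}

\begin{proof}
On $\Omega$, $f$ is the sum of the centred field $\psi_x=\theta_xf$, which has bounded size. Split it by \eqref{eq:split}. Apply Lemma \ref{lem:ent} to $\pm t\psi^+$ with the measure $\nu$, and to $\pm t\psi^-\circ\iota$ with the measure $\iota_*\nu$. For small $t>0$ this gives $t|\int f\,d\nu|\lesssim\delta-h_\nu+t^2$. Now optimise in $t$.
\end{proof}

\section{Thermodynamic formalism}

\subsection{Pressure and Schr\"odinger operators}

\begin{lemma}\label{lem:schur}
Let $0\le V\le1$ and $0<\lambda\le1$, and assume that $P(F_V)<\delta+\lambda$. Then for every function $q\ge0$ on $N/\Gamma$,
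\[
\int_{N/\Gamma}\int_Ne^{-(\delta+\lambda)d(x,y)}(Vq)(x)\,(Vq)(y)\,dy\,dx\lesssim\int_{N/\Gamma}Vq^2dx .
\]
\end{lemma}

\begin{proof}
We may assume $V\ne0$. Write $F=F_V$. Then $F\lesssim1$ and $\log F$ is $2\delta$-Lipschitz. We first check that
\begin{equation}\label{eq:F2}
\int_NK(z,p)^2F(p)^2dp\lesssim F(z).
\end{equation}
By Cauchy--Schwarz and \eqref{eq:vol}, $F(p)^2\lesssim\int_NK(p,y)^2e^{-\varepsilon d(p,y)}V(y)dy$. If $p'$ is the projection of $p$ to $[z,y]$, then
\[
K(z,p)^2K(p,y)^2e^{-\varepsilon d(p,y)}\lesssim K(z,y)^2K(p,p')^4e^{-\varepsilon d(p',y)}.
\]
By \eqref{eq:vol}, the integral of the right side over $p\in N$ is $\lesssim K(z,y)^2$. This proves \eqref{eq:F2}.

Put $W=cF$, with $c\in(0,1)$ a small constant such that $W\le\varepsilon$. As $W$ is Lipschitz, $\int_x^yW$ changes by $O(1)$ when $x$ and $y$ move by $O(1)$. The function
\[
\Theta(z)=\int_NK(z,y)^2e^{\int_z^yW}V(y)\,dy
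\]
is bounded on $N$. We have $e^{\int_z^yW}=1+\int_{[z,y]}W(p)e^{\int_p^yW}dp$. Thickening the segment to its $1$-neighbourhood in $N$ gives
\[
\Theta\le F+\mathcal T\Theta,\qquad\text{where}\quad\mathcal Tf(z)=C_2\int_NK(z,p)^2W(p)f(p)\,dp
\]
and $C_2$ is independent of $c$. For $c$ small, $\mathcal T$ has norm at most $1/2$ on $L^\infty(N)$, and $\mathcal TF\le F/2$ by \eqref{eq:F2}. Iterating, we get $\Theta\le2F\lesssim W$.

Now let $L(x,p)=\exp\int_x^p(W-\delta-\lambda)$ for $x,p\in N$. Let $z_j\in[x,p]$ be the point at integer distance $j$ from $x$. If $y$ projects to $[x,p]$ within distance $1$ of $z_j$, then $[x,y]$ and $[y,p]$ pass within $O(1)$ of $z_j$. Hence
\[
e^{-(\delta+\lambda)d(x,y)}L(y,p)\lesssim L(x,p)\,e^{-\int_x^{z_j}W}K(z_j,y)^2e^{\int_{z_j}^yW}.
\]
Consequently
\[
\int_Ne^{-(\delta+\lambda)d(x,y)}V(y)L(y,p)\,dy\lesssim L(x,p)\sum_jW(z_j)e^{-\int_x^{z_j}W}\lesssim L(x,p).
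\]
The last step compares the sum with $\int_{[x,p]}We^{-\int W}\le1$, using that $W$ is bounded and $\log W$ is Lipschitz.

Fix $o\in N$. Since $P(W)\le P(F)<\delta+\lambda$, the series $h(x)=\sum_\gamma L(x,\gamma o)$ converges, by Theorem \ref{thm:vp}. It is positive and $\Gamma$-invariant, and
\[
\int_Ne^{-(\delta+\lambda)d(x,y)}V(y)h(y)\,dy\lesssim h(x).
\]
The lemma follows from $2q(x)q(y)\le q(x)^2h(y)/h(x)+q(y)^2h(x)/h(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Theorem \ref{thm:A} (1), applied with $h_\nu\to\delta$, shows that $\mathbf e(0)=0$. As $\mathbf e$ is convex and monotone, $0\le t\mathbf e(V)\le\mathbf e(tV)$ for $t\ge1$. By \eqref{eq:prof} and Theorem \ref{thm:A} (1), for some constant $C'$,
\[
h_\nu+\int F_V\,d\nu-\delta\le C'\int_{N/\Gamma}Vu_\nu^2\phi^2dx-\frac{\E(u_\nu)}{C'}\le\frac{\|u_\nu\|^2}{C'}\,\mathbf e(C'^2V).
\]
This gives the upper bound.

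For the lower bound, take $\lambda>P(F_V)-\delta\ge0$. We must show that
\begin{equation}\label{eq:goal}
I:=\int_{N/\Gamma}Vu^2\phi^2dx\lesssim\E(u)+\lambda\|u\|^2 .
\end{equation}
This is clear if $\lambda\ge1$, so let $\lambda<1$. We may assume that $u\ge0$ has bounded support. The field $S=(Vu)^\flat$ has size $s=Vu$, and $\|s\|^2\le I$. Proposition \ref{prop:corr} and Lemma \ref{lem:schur}, with $q=u\phi$, give $[S]^2_\lambda\lesssim I$. By Lemma \ref{lem:hardy} and \eqref{eq:dual},
\[
I\le\langle S,\check u\rangle+O\big(I^{1/2}\E(u)^{1/2}\big)\lesssim I^{1/2}\big(\E(u)+\lambda\|u\|^2\big)^{1/2}.
\]
This is \eqref{eq:goal}. The statement about the Hardy inequality follows, since that inequality says that $\mathbf e(V/C_V)=0$.
\end{proof}

\subsection{Prescribed profiles and the entropy at infinity}

\begin{proof}[Proof of Theorem \ref{thm:A} (2)]
For measurable $V\colon N/\Gamma\to[0,1]$ and $\nu\in\M_g$, put
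\[
\mathcal L(V,\nu)=\int_{N/\Gamma}V\,(u^2-C^2u_\nu^2)\,\phi^2dx+C(\delta-h_\nu).
\]
Theorem \ref{thm:C} gives $\int Vu^2\phi^2dx\le C(\E(u)+P(F_V)-\delta)$. By \eqref{eq:prof}, if $C$ is large this implies $\inf_\nu\mathcal L(V,\nu)\le C\E(u)$ for every $V$. The function $\mathcal L$ is affine in each variable. It is continuous in $V$, which ranges over a weak-$*$ compact convex subset of $L^\infty$. By the minimax theorem \cite{fa}, $\inf_\nu\sup_V\mathcal L\le C\E(u)<C\kappa$. The supremum over $V$ replaces the integrand by its positive part, and the claim follows after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\nu_k\rightharpoonup0$. If $Q\subset N/\Gamma$ is bounded, then $F_{\mathbf 1_Q}$ vanishes at infinity. By \eqref{eq:prof}, $u_{\nu_k}\to0$ in $L^2$ on bounded sets, while $\|u_{\nu_k}\|\asymp1$. Theorem \ref{thm:A} (1) gives $\les\lesssim\delta-h_\infty$.

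Conversely, let $Q_k$ be bounded sets exhausting $N/\Gamma$. Put $V_k=t(1-\mathbf 1_{Q_k})$ with $t=c(\delta-h_\infty)$. Choose the constant $c>0$ so that $t\le1$ and $F_{V_k}\le\delta-h_\infty$. Note that $F_{V_k}\to0$ locally uniformly. If a subsequence of $\nu_k\in\M_g$ converges vaguely to a measure of mass $c'$, then along it
\[
\limsup\int F_{V_k}\,d\nu_k\le(1-c')(\delta-h_\infty).
\]
With Theorem \ref{thm:esc} this shows that $P(F_{V_k})\to\delta$. By Theorem \ref{thm:C}, $\mathbf e(V_k/C)\to0$. On the other hand, testing on the sequences that define $\les$ gives $\mathbf e(V_k/C)\ge t/C-\les$. Hence $\les\ge t/C$.
\end{proof}

\section{The central limit theorem}

In this section $m$ is a probability measure, and constants may depend on $M$ and $f$. On $\Omega$, the H\"older function $f$ is the sum of the field $(\theta_xf)$. Its size is bounded, and therefore square integrable. For every $f\in L^2(m)$,
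\begin{equation}\label{eq:abel}
[f]_\lambda^2=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}\|S_tf\|_2^2\,dt,\qquad\|S_Tf\|_2\le3\sqrt T\,[f]_{1/T}.
\end{equation}
The inequality follows from $S_Tf=T^{-1}S_TH+H-H\circ g_T$, where $H=G_{1/T}f$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
\emph{Step 1: the equivalence.} If (1) holds, then $[f]_\lambda$ is bounded, and (2) follows from \eqref{eq:dual} as $\lambda\to0$.

Assume (2), and put $\bar f(x)=\phi(x)^{-2}\int\theta_xf\,d\widetilde m$, so that $\int f\check u\,dm=\int\bar fu\phi^2dx$. By the Riesz representation theorem there is a vector field $Y$ with $\|Y\|<\infty$ and
\[
\int_{N/\Gamma}\bar fu\,\phi^2dx=\int_{N/\Gamma}Y\cdot\nabla u\;\phi^2dx\qquad(u\in H^1).
\]
Apply this to $u(x)=\phi(x)^{-2}\int e_xH\,d\widetilde m$, with $H$ any bounded Borel function on $T^1M$. We find that $\bar f^\flat$ is almost everywhere the sum of the molecules $\phi^2\,Y\cdot\nabla_x(e_x/\phi^2)$. By \eqref{eq:grad} they are centred, of size $\lesssim|Y|$. The molecules $\theta_xf-\bar f(x)e_x$ are centred too, because $\mu$ has no atoms. So $f$ is almost everywhere the sum of a centred field with square integrable size $a$. Now Proposition \ref{prop:sector} and \eqref{eq:abel} give (1).

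If $f$ is odd, (2) is trivial, and $(\theta_xf)$ is a centred field of bounded size. From now on we assume (1) and (2).

\emph{Step 2: uniform integrability.} Let $\psi$ be a forward field of size at most $1$, and let $T\ge1$. Apply Proposition \ref{prop:exp} to $\pm T^{-1/2}\psi$ with $r=1$, and integrate over $o\in N/\Gamma$. This gives
\[
\int\exp(T^{-1/2}|S_T\psi|)\,dm\lesssim1 .
\]
By time reversal the same holds for backward fields. So every centred field of bounded size has $\int(S_T\psi)^4dm=O(T^2)$. The part of the field of Step 1 where $a>k$ contributes $O(T\|a\mathbf 1_{a>k}\|^2)$ to the second moment of $S_Tf$, by Proposition \ref{prop:sector}. Hence the variables $(S_Tf)^2/T$, for $T\ge1$, are uniformly integrable.

\emph{Step 3: $[f]_\lambda$ converges as $\lambda\to0$.} The form $[\cdot]_\lambda^2$ is $\iota$-invariant, so it is additive over the even and odd parts of $f$. We may thus assume $f\circ\iota=\pm f$. With $H=G_\lambda f$,
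\[
\frac d{d\lambda}[f]_\lambda^2=-\langle G_\lambda^*f,G_\lambda f\rangle=\mp\langle H\circ\iota,H\rangle .
\]
Since $[f]_\lambda$ is bounded, it suffices to show that $\langle H\circ\iota,H\rangle\ge-O(\lambda^{-1/2})$.

Let $H_x(\xi)=H(v_{x,\xi})$. As $f$ is H\"older and $|\cD H|\le2\sup|f|$,
\begin{equation}\label{eq:H}
|H(v)-H_x(v^+)|\lesssim1+d(x,\pi v).
\end{equation}
Let $c_x$ and $n(x)-1$ be the means of $H_x$ and $|H_x|$ for $\mu_x/\phi(x)$. Integrating \eqref{eq:H} against $e_x\,d\widetilde m$ and using \eqref{eq:vol}, we get $\|n\|\lesssim1+\|H\|_2\lesssim\lambda^{-1/2}$.

Let $A_x$ be the symbol of $\theta_x$, which is symmetric and non-negative. Up to an error $O(n\phi^2)$, the integral $\int\theta_x(H\circ\iota)H\,d\widetilde m$ equals
\begin{align*}
\iint A_xH_x(\eta)H_x(\xi)\,d\mu_xd\mu_x
&=\iint A_x\big(c_x^2+(H_x(\eta)+c_x)(H_x(\xi)-c_x)\big)d\mu_xd\mu_x\\
&\ge\phi(x)\int\beta_xH_x\,d\mu_x .
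\end{align*}
Here $\beta_x$ is the function $\phi(x)^{-1}\int A_x(\eta,\cdot)(H_x(\eta)+c_x)\,d\mu_x(\eta)$ minus its mean. Its H\"older norm is $\lesssim n(x)$. So $\psi_x=\beta_x(v^+)e_x$ is a centred field of size $\lesssim n$. Integrating over $x$ and using \eqref{eq:H} again,
\[
\langle H\circ\iota,H\rangle\ge\langle\psi,G_\lambda f\rangle-O(\|n\|)\ge-O(\|n\|),
\]
where the last step is \eqref{eq:sector}. This is the required bound.

\emph{Step 4: the limit law.} Let $Z_T(t)=T^{-1/2}S_{tT}f$ for $t\in\R$. Every sequence of times tending to infinity has a subsequence $T_k$ along which $(Z_T(t))_{t\in\mathbb Q}$ converges in law. The limit $Z$ has stationary increments.

For fixed $s$, the difference $Z_T(t)\circ g_s-Z_T(t)$ tends to $0$ uniformly. By ergodicity, the limit law is therefore unchanged if $m$ is replaced by any probability $m'\ll m$ (Eagleson's argument \cite{ea}). Take for $m'$ the normalised image of $\mu_o|_{U^-}\otimes\mu_o|_{U^+}\otimes dt$ on $\{0\le t_o\le1\}$, where $U^\pm$ are disjoint compact sets of positive measure. Under $m'$ the endpoints $v^-$ and $v^+$ are independent. Up to $O(T^{-1/2})$, $Z_T(t)$ depends only on $v^+$ for $t\ge0$, and only on $v^-$ for $t\le0$. So the past and the future of $Z$ are independent, and $Z$ has independent increments.

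Thus $Z(1)$ is a sum of $k$ independent centred copies of $Z(1/k)$. By Step 2 the variables $kZ(1/k)^2$ are uniformly integrable. Lindeberg's theorem shows that $Z$ has the laws of a Brownian motion with some variance $\sigma^2\ge0$. By Step 2 again, $\|S_{tT_k}f\|_2^2/T_k\to\sigma^2t$ for rational $t\ge0$, and by (1) for all $t\ge0$. Then \eqref{eq:abel} and dominated convergence give $[f]^2_{1/T_k}\to\sigma^2/2$. By Step 3, $\sigma$ does not depend on the subsequence. This proves convergence in law. For odd $f$, the fourth moment bound of Step 2 gives tightness of the paths, and hence the invariance principle.

\emph{Step 5: positivity of the variance.} Suppose that $\sigma=0$, so that $[f]_\lambda\to0$. Let $w\in T^1_xX$ satisfy $g_\ell w=\gamma w$ with $\gamma\in\Gamma$ and $\ell>0$, and put $p=S_\ell f(w)$. Given $k\ge1$, choose a Lipschitz function $\vartheta\ge0$ with $\int\vartheta\,d\widetilde m=1$. Take its support so close to $w$ that $|S_{k\ell}f-kp|\le1$ on it, and so that
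\[
\psi=\vartheta-\vartheta\circ\gamma^k\circ g_{-k\ell}
\]
is supported in a small neighbourhood of $w$ independent of $k$. Since $\lambda G_\lambda f\to0$ in $L^2(m)$,
\[
\int\psi\,G_\lambda f\,d\widetilde m=\int\vartheta\,S_{k\ell}(f-\lambda G_\lambda f)\,d\widetilde m\longrightarrow kp+O(1)\qquad(\lambda\to0).
\]
Let $A$ be the symbol of $\psi$ at $x$, and put $\beta=\int A(\eta,\cdot)\,d\mu_x(\eta)$. Then $\int\beta\,d\mu_x=0$ and $\int|\beta|\,d\mu_x\le2$. Fix a Lipschitz $q\ge0$ supported near $w^-$ with $\int q\,d\mu_x=1$, and let $\psi'=q(v^-)\beta(v^+)e_x$. This function is supported in a compact set independent of $k$. By \eqref{eq:H} and its time reversal,
\[
\int(\psi-\psi')\,G_\lambda f\,d\widetilde m=O(1),\qquad\int\psi'\,G_\lambda^*f\,d\widetilde m=O(1),
\]
uniformly in $k$ and $\lambda$.

The function $\psi'$ is a centred molecule at every point near $x$. Averaging over such points, we see that $\Psi=\sum_{\gamma'\in\Gamma}\psi'\circ\gamma'$ is the sum of a centred field. So $[\Psi]_\lambda$ is bounded in $\lambda$, and \eqref{eq:cs} gives $\int\psi'(G_\lambda f+G^*_\lambda f)\,d\widetilde m\to0$. Altogether $kp=O(1)$ for all $k$, so $p=0$.
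\end{proof}

\section{Examples}

\begin{example}[Property (H)]\label{ex:H}
Volume comparison gives $\omega\le(n-1)b$. For a geometrically finite hyperbolic manifold, $\omega$ is at most the Assouad dimension of the limit set. This equals $\max(\delta,k)$, where $k$ is the maximal rank of a cusp \cite{fr}, and $k<2\delta$ \cite{be}. If $\Gamma$ is a subgroup of a convex cocompact group $\Gamma_0$, then $\omega\le\delta_{\Gamma_0}$. If moreover $\Gamma$ is normal, then $\delta_{\Gamma_0}<2\delta$ \cite{myj}.

On the other hand, a parabolic subgroup with exponent $\delta_p$ forces $\omega\ge2\delta_p$. So our results do not cover cusps with $\delta_p=\delta$. Some hypothesis is necessary. There are hyperbolic manifolds with full limit set and $\delta<(n-1)/2$ \cite{pa}. For them the bottom of the spectrum of the Laplacian is $(n-1)^2/4$ \cite{su}, so $\mathbf e(0)=-((n-1)/2-\delta)^2<0$ and Theorem \ref{thm:C} fails.
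\end{example}

\begin{example}[Phase transitions]\label{ex:pt}
Let $M$ be a $\Z^d$-cover, $d\ge1$, of a closed negatively curved manifold. Then $h_\infty=\delta=\omega$, and we may use the density of the closed manifold, for which $\phi\asymp1$. Let $F$ be a H\"older potential comparable to $V=(1+d(o,\cdot))^{-q}$, with $q>0$. Then $P(tF)=\delta$ exactly for $t\le t'$, for some $t'\ge0$.

By discretisation \cite{cs}, $\mathbf e(tV)$ behaves for small $t$ like the corresponding quantity on $\R^d$, up to constant factors in $t$. Theorem \ref{thm:C}, Hardy's inequality and the weak coupling estimates for Schr\"odinger operators (see \cite{si}) give the following. We have $t'>0$ if and only if $d\ge3$ and $q\ge2$. As $t\downarrow0$,
\begin{align*}
P(tF)-\delta&\asymp t^{2/(2-q)}&&\text{if }q<\min(2,d),\\
P(tF)-\delta&\asymp t^2&&\text{if }q>d=1,\\
-\log(P(tF)-\delta)&\asymp1/t&&\text{if }q>d=2.
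\end{align*}
In the last case the transition has infinite order.
\end{example}

\begin{example}[Finite measure without a gap]\label{ex:crit}
Let $(M,\mathsf g_0)$ be a $\Z^5$-cover of a closed hyperbolic surface. Put $\mathsf g_s=e^{-2s\beta}\mathsf g_0$ for $0\le s\le s_0$. Here $\beta\colon M\to[0,1]$ is smooth, compactly supported, equal to $1$ on a large ball, and has first and second derivatives bounded independently of that ball. For $s_0$ small these metrics are negatively curved and satisfy (H) after rescaling. They all have $h_\infty=1$, since $h_\infty$ is unchanged by compact perturbations \cite{st}. The exponent $\delta_s$ is continuous and non-decreasing. If the ball contains the convex core of a convex cocompact subgroup of exponent close to $1$, then $\delta_{s_0}>1$. Let $s_*$ be the largest $s$ with $\delta_s=1$.

For $s>s_*$ the Bowen--Margulis measure is finite \cite{st}, so almost every ray enters $\operatorname{supp}\beta$. Until it does, it is a hyperbolic geodesic. Sorting rays by their first entry and using \eqref{eq:shadow}, we get
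\[
\phi_s(x)/\phi_s(o)\lesssim\sum_{\gamma\in\Gamma}e^{-d_0(x,\gamma o)}\lesssim(1+d_M(o,x))^{-3}.
\]
The second bound is the usual estimate for the Green function of a $\Z^5$-cover. The right side is square integrable on $M$. As $s\downarrow s_*$ the Busemann cocycles converge uniformly on $\partial X$, so a weak limit of the normalised densities is a Patterson--Sullivan density for $\mathsf g_{s_*}$ with $\phi\in L^2(M)$. Thus $\mathsf g_{s_*}$ has finite Bowen--Margulis measure and $h_\infty=\delta$, and Theorem \ref{thm:D} applies to it.
\end{example}

\end{document}
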